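\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{exple}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\hD}{\widehat{\mathcal D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kh}{Kh}

\title{The categorified Temperley-Lieb algebra as a singularity category}
\author{Claude}
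\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the derived category of Khovanov's arc algebra is the graded singularity category of an explicit hypersurface. The equivalence holds over the integers, respects the Temperley-Lieb and braid actions, and turns the Jucys-Murphy braids into line bundles. We deduce a formula for the integral Khovanov homology of every Coxeter knot and a bound on the torsion in every twist family.
\end{abstract}
\tableofcontents

\section*{Introduction}
We look for an algebraic variety whose sheaves give exactly the categorified Temperley-Lieb algebra, together with its morphisms and its braid complexes.

Elias \cite{El} categorified the Temperley-Lieb algebra by a quotient of the category of Soergel bimodules, and observed that the morphism spaces live on the union of the Weyl lines. Gobet \cite{Go} then realized the Kazhdan-Lusztig basis by bimodules over the functions on this union. His product is associative only on a restricted class of bimodules, and the relation with Stroppel's projective functors \cite{St1} is left as an expectation. The categorification used in topology is given by Khovanov's arc algebra $H_n$ \cite{Kh1}, which Stroppel \cite{St2} recovered from parabolic category $\cO$.

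On the geometric side, Cautis and Kamnitzer \cite{CK} let tangles act on coherent sheaves and recovered Khovanov homology over $\mathbb C$. They asked how their categories compare with those of Khovanov and Stroppel. They also expected, from mirror symmetry, a category of coherent sheaves equivalent to the Fukaya category of the Seidel-Smith manifold. In characteristic zero, the part of that Fukaya category generated by crossingless matchings is now known to be governed by $H_n$ \cite{AS}. The sheaves attached to crossingless matchings are compared with $H_n$ in \cite{SW,MW}. However, the whole category of coherent sheaves on the relevant variety $\cY_n$ is too large. Its Grothendieck group has rank $\binom{2n}{n}$ instead of the Catalan number, and it describes tangles in an annulus \cite{AN}.

Our solution is to pass to a hypersurface. A nilpotent $2\times2$ matrix determines a function $\mu$ on $\cY_n$. Let $\cX_n\subset\cY_n\times\mathbb A^2$ be defined by $\mu=\xi\eta$; it carries an action of a torus $\mathbb T$ of rank two. We prove (Theorem \ref{thm:main}) that over $\Z$ or any field, after adding direct summands on the left,
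$$D^b(\mathrm{coh}^{\mathbb T}\cX_n)/\mathrm{Perf}\ \simeq\ D^b(H_n\text{-mod}).$$
The Kazhdan-Lusztig basis corresponds to line bundles on the components of a Springer fibre. Cups, caps and crossings correspond to Khovanov's functors, and the Jucys-Murphy braids act by tensoring with line bundles. Weyl lines enter through the proof: they index the singular points of a deformation of $\cX_n$, and this is how we identify the algebra, signs included.

We give two applications. First, the integral Khovanov homology of any Coxeter knot, and of the closure of any product of Jucys-Murphy braids, is the hypercohomology of a complex of logarithmic forms on an iterated $\mathbb P^1$-bundle (Theorem \ref{thm:cox}). This includes all torus knots, with their torsion. It is a finite counterpart of the stable model of Gorsky, Oblomkov and Rasmussen \cite{GOR}, studied in \cite{BGHW}. It is not a closed formula for the Betti numbers, and among the other torus links it covers only the $T(kn,n)$. Second, the torsion of Khovanov homology has bounded exponent in any family of links obtained by adding full twists (Theorem \ref{thm:tors}).

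Several ideas come from earlier work. The varieties and functors are those of \cite{CK}, and the relation between crossings and line bundles is that of \cite{BR,AN}. That Jucys-Murphy braids should be line bundles was conjectured for Soergel bimodules in \cite{GNR}. Oblomkov and Rozansky proved it in their own link homology, by trivializing the first line bundle, and computed that homology for Coxeter links \cite{OR1,OR2}. We know of no proof that its $\mathfrak{gl}_2$ version \cite{OR3} is Khovanov homology. That filling in the annulus should correspond to adding a potential is the usual expectation in mirror symmetry; compare \cite{ADLSZ}.

\medskip\noindent
\textit{Organization of the paper}. Section 1 characterizes the arc algebra by its restriction to Weyl lines. Section 2 introduces the hypersurface and its functors. Section 3 proves the equivalence, and Section 4 contains the applications.

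\section{Combinatorics of matchings and Weyl lines}
The ground ring $\Bbbk$ is either $\Z[h]$, or else $\Z$ or a field, in which case we put $h=0$.

\subsection{Matchings}
A \textbf{matching} is a crossingless matching of the points $1,\dots,2n$. We write $o$ for the nested matching, with arcs $(i,2n+1-i)$. Let $|ab|$ be the number of circles obtained by gluing $b$ to the mirror image of $a$. We call $b,c$ \textbf{adjacent} if $|bc|=n-1$. In that case $|ac|=|ab|\pm1$ for all $a$, since every arc joins an odd point to an even one and $|ab|$ therefore counts the cycles of a permutation.

\begin{lem}\label{lem:path}
If $a\ne b$, some $b'$ adjacent to $b$ satisfies $|ab'|=|ab|+1$.
\end{lem}
\begin{proof}
Take an arc $(i,i+1)$ of $a$. If it belongs to $b$, delete it and use induction. Otherwise replace the two arcs of $b$ at $i$ and $i+1$ by $(i,i+1)$ and the arc joining their other ends.
\end{proof}

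A \textbf{weight} is an element $\lambda\in\{0,1\}^{2n}$ with $n$ entries equal to $1$. It is \textbf{compatible} with $a$ if every arc of $a$ joins a $0$ to a $1$. The weight $\lambda^0=(0,1,\dots,0,1)$ is compatible with all matchings. Put
$$R_{ab}=\Z[h][x_1,\dots,x_{2n}]/\big(x_i^2-hx_i,\ \ x_i+x_j-h\ \text{ for }(i,j)\text{ an arc of $a$ or $b$}\big),$$
with all variables in degree $2$. This is the ring of functions on the union of the lines $x=h\lambda$, for $\lambda$ compatible with $a$ and $b$; modulo constant vectors these are Weyl lines. It is free over $\Z[h]$ of graded rank $(1+q^2)^{|ab|}$. After inverting $h$ it splits as a product of copies of $\Z[h^{\pm1}]$, with idempotents $\epsilon_\lambda$.

\subsection{Recognizing the arc algebra}
We view the arc algebra $H_n$ as a graded category whose objects are the matchings. The space $\Hom(a,b)$ is the tensor product of $|ab|$ copies of the Frobenius algebra $\Bbbk[X]/(X^2-hX)$, and composition is given by saddle cobordisms. The element $1_{ab}=1\otimes\dots\otimes1$ has degree $n-|ab|$ and $X$ has degree $2$, which is opposite to the usual quantum degree. Modules are graded and finitely generated, and maps $M\to N\{j\}$ are maps of degree $j$.

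We use the following facts \cite{Kh1,Kh2,BN}. Inserting an arc $(i,i+1)$ defines the cup functor $G_i$. If $F_i$ is the cap functor, the left and right adjoints of $G_i$ are $F_i\{1\}$ and $F_i\{-1\}$. The positive crossing $\sigma_i$ acts on complexes as the fibre of the unit $\mathrm{id}\to G_iF_i\{1\}$, and this defines an action of the braid group. Composing these functors along a link diagram computes Khovanov homology (Bar-Natan's version if $\Bbbk=\Z[h]$). For a braid $\beta$ of writhe $\mathrm{wr}(\beta)$ on the first $n$ strands, the normalization is
\begin{equation}\label{eq:closure}
\Hom(o,\beta\, o\,[i]\{j\})=\Kh^{i,\,n+\mathrm{wr}(\beta)-j}(\widehat\beta).
\end{equation}

\begin{defn}
An \textbf{arc category} is a graded $\Z[h]$-linear category whose objects are the matchings, with endomorphisms $x_1,\dots,x_{2n}$ of degree $2$ of the identity functor, such that:
\begin{enumerate}
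\item each $\Hom(a,b)$ is a free $R_{ab}$-module on one generator $1_{ab}$, of degree $n-|ab|$;
\item after inverting $h$, the map $\epsilon_\lambda1_{ab}$ is an isomorphism $\epsilon_\lambda a\to\epsilon_\lambda b$ whenever $\lambda$ is compatible with $a$ and $b$.
\end{enumerate}
\end{defn}
Over $\Z[h]$, the category $H_n$ is an arc category. The operator $X$ at the point $i$ is $x_i$ for $i$ odd and $h-x_i$ for $i$ even. Condition 2 holds because inverting $h$ splits the Frobenius algebra into two factors of rank one.

\begin{prop}\label{prop:recog}
Every arc category is isomorphic to $H_n$, by an isomorphism preserving the $x_i$. A graded functor $H_{n-1}\to H_n$ which inserts the arc $(i,i+1)$, preserves the operators $x_j$ at the other points, and sends generators $1_{ab}$ to generators, is isomorphic to $G_i$.
\end{prop}
\begin{proof}
Write $1_{bc}1_{ab}=\gamma_{abc}1_{ac}$. By condition 2, the value of $\gamma_{abc}$ at $\lambda^0$ is a homogeneous unit, so it is a power of $h$ times a sign $s_{abc}$. Associativity gives $s_{abc}=s_{oab}s_{obc}s_{oac}$. Replacing $1_{ab}$ by $s_{oab}1_{ab}$ therefore makes all these signs positive.

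Suppose that $b,c$ are adjacent. If $|ac|=|ab|-1$, then $\gamma_{abc}$ has degree $0$, so it equals $1$. Otherwise it has degree $2$, and it vanishes at the weights not compatible with $b$. Let $X_1,X_2$ be the variables of the two circles created by the saddle from $b$ to $c$. These weights are those with $X_1\ne X_2$. Hence $\gamma_{abc}$ is a multiple of $X_1+X_2-h$, and it is determined by its value at $\lambda^0$.

Thus left multiplication by $1_{bc}$, for $b,c$ adjacent, is the same in all arc categories. By Lemma \ref{lem:path} every $1_{ab}$ is a product of such elements. This proves the first claim.

Two functors as in the second claim differ on $1_{ab}$ by signs $t_{ab}$. Since $\gamma_{abc}\neq0$, we have $t_{ac}=t_{bc}t_{ab}$. The signs $t_{oa}$ then define an isomorphism between them.
\end{proof}

\section{Coherent sheaves on a hypersurface}
\subsection{Lattices}
In the free $\Bbbk[z^{\pm1}]$-module $\mathbb K$ with basis $e_1,e_2$, put $L_0=\Bbbk[z]^2$ and $L_-=z^{-1}\Bbbk[z^{-1}]^2$. Let $Y_m$ be the scheme of chains $L_0\supset L_1\supset\dots\supset L_m$ such that each $\cL_i=L_{i-1}/L_i$ is a line bundle killed by $z$. It is an iterated $\mathbb P^1$-bundle. The divisors
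$$D_0=\{e_1\in L_1\},\qquad D_i=\{L_{i+1}=zL_{i-1}\}\quad(1\le i<m)$$
are the zero loci of $e_1\in\cL_1$ and of $z:\cL_i\to\cL_{i+1}$. They are smooth with normal crossings. For $i\ge1$, deleting $L_i,L_{i+1}$ and dividing the later lattices by $z$ gives a $\mathbb P^1$-bundle $\pi_i:D_i\to Y_{m-2}$.

Let $\cY_n\subset Y_{2n}$ be the open set where $z^{-n}L_{2n}$ is a complement of $L_-$. There this lattice is generated by the columns of a unique matrix $1+A_1z^{-1}+\dots+A_nz^{-n}$. The map $A=(A_1,\dots,A_n)$ from $\cY_n$ to affine space is proper, and its zero fibre is the Springer fibre $\cS_n=\{L_{2n}=z^nL_0\}$.

\begin{defn}
Define $\theta$ by $\theta e_1=he_1-e_2$ and $\theta e_2=0$. Put $\mu=\tr(\theta A_1)$, and let $\cX_n\subset\cY_n\times\mathbb A^2$ be the hypersurface $\mu=\xi\eta$.
\end{defn}
The projection $\cX_n\to\cY_n$ is flat and the maps $\pi_i$ preserve $A$. So all our diagrams pull back flatly to the $\cX_n$, and we keep the same notation for them.

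Let $\mathbb T$ be the torus with character lattice $\{(r,s)\in\Z^2: r\equiv s \bmod 2\}$, and put $\kappa=(1,-1)$. We let $\mathbb T$ act through the degrees
$$\deg z=2\kappa,\quad \deg e_1=\deg\xi=(0,0),\quad \deg e_2=\deg h=(0,2),\quad\deg\eta=(2,0).$$
Then $\deg\mu=(2,0)$, and the entries of $A_k$ have first degree $2k$. From now on sheaves are $\mathbb T$-equivariant, functors are derived, and $M(\gamma)_{\gamma'}=M_{\gamma+\gamma'}$.

\begin{lem}\label{lem:crit}
At a geometric point of $\cS_n$, we have $d\mu=0$ if and only if every $L_i$ is stable under $\theta$.
\end{lem}
\begin{proof}
Let $g$ be a $z$-linear endomorphism of $L_i$ and let $\tau^2=0$. Replacing $L_j$ by $(1+\tau g)L_j$ for all $j>i$ gives a tangent vector. These vectors span the tangent space of the iterated $\mathbb P^1$-bundle. The value of $d\mu$ on such a vector is $\mathrm{Res}\,\tr(\theta g)$, and $\End(L_i)$ is its own orthogonal for the residue pairing.
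\end{proof}
Since $e_1$ is never an eigenvector of $\theta$, the scheme $\cX_n$ is smooth over $\Bbbk$ at the points above $\cS_n\cap D_0$.

\subsection{The singularity category}
\begin{defn}
Put $\hD_n=D^b(\mathrm{coh}^{\mathbb T}\cX_n)/\mathrm{Perf}$. Let $\cD_n$ be the thick subcategory generated by the sheaves supported above $\cS_n$. Both are taken with their dg enhancements.
\end{defn}
If $\mathsf j$ is the inclusion of $\cX_n$ in $\cY_n\times\mathbb A^2$, there is a natural triangle
\begin{equation}\label{eq:u}
\mathsf j^*\mathsf j_*M\longrightarrow M\xrightarrow{\ u\ }M(-2,0)[2].
\end{equation}
Its first term is perfect, so $u$ is invertible in $\hD_n$. We put
$$M\{1\}=M(-\kappa)[1],\qquad \Hom^{i,j}(M,N)=\Hom_{\hD_n}(M,N[i]\{j\}),$$
and write $\Hom^\bullet$ for the sum over all $i,j$. In $\hD_n$ we have $M(r,s)\cong M[r]\{s\}$. We write $\Ext^*$ for the sum of the equivariant Ext groups over all degrees and twists.

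\begin{lem}\label{lem:fg}
\begin{enumerate}
\item $\Hom^\bullet(M,N)[u^{\pm1}]=\Ext^*_{\cX_n}(M,N)[u^{-1}]$.
\item Let $\cM$ be a line bundle on $\cY_n$ generated by finitely many homogeneous sections. Then $\bigoplus_{k\ge0}\Hom^\bullet(M,\cM^k\otimes N)$ is finitely generated over the polynomial ring on these sections, $\xi$, $\eta$ and the entries of $A$.
\item $\Hom^{i,j}(M,N)=0$ for all $j$ if $i\ll0$.
\end{enumerate}
\end{lem}
\begin{proof}
If $B$ is perfect, then $\Hom(B,N(\gamma)[c])=0$ for all $\gamma$ when $c\gg0$. So the powers of $u$ are cofinal among the maps out of $N$ with perfect cone. This gives 1.

For 2, put $\mathsf E=\bigoplus_k\Ext^*_{\cX_n}(M,\cM^k\otimes N)$. By (\ref{eq:u}), $\mathsf E/u\mathsf E$ embeds in the same sum computed on $\cY_n\times\mathbb A^2$. That sum is finitely generated, by Serre's finiteness theorem and the properness of $A$. As $\mathsf E$ is bounded below in cohomological degree, it becomes finitely generated after adjoining $u$ to the ring. Now invert $u$ and set it equal to $1$.

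Claim 3 follows from 2 with $\cM=\cO$, since all ring generators have nonnegative first degree.
\end{proof}
By part 1, $\Hom^\bullet(M,N)$ is computed by the complex of sheaves $R\mathcal{H}om(M,N)[u^{-1}]$, which is acyclic wherever $\cX_n$ is regular.

\subsection{Cups, caps and crossings}
Put $\cN_i=\cL_i^{-1}(-i\kappa)$. Then
\begin{equation}\label{eq:lines}
\cO(D_i)=\cN_i\cN_{i+1}^{-1}(\kappa),\qquad \omega_{\pi_i}=\cN_i\cN_{i+1}^{-1}(-\kappa).
\end{equation}
Multiplication by $z$ gives $\pi_i^*\cN_{j-2}=\cN_j$ for $j\ge i+2$, and $\cN_i=\cN_{i+2}$ on $D_i\cap D_{i+1}$. For $j<i$ we have $\pi_i^*\cN_j=\cN_j$. Writing $\iota$ for the inclusion of $D_i$, define functors between $\hD_{n-1}$ and $\hD_n$ by
$$G_i=\iota_*(\cN_i\otimes\pi_i^*-),\qquad F_i=\pi_{i*}(\cN_{i+1}^{-1}\otimes\iota^*-).$$
They are well defined and preserve the subcategories $\cD$, since the maps involved are proper, of finite Tor dimension and compatible with $A$.

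\begin{prop}\label{prop:TL}
The left and right adjoints of $G_i$ are $F_i\{1\}$ and $F_i\{-1\}$. The unit $M\to F_iG_iM\{-1\}$ has cone $M\{-2\}$. We have $F_{i\pm1}G_i\cong\mathrm{id}$, and distant cups and caps commute, with the evident renumbering.
\end{prop}
\begin{proof}
The adjoints are given by Grothendieck duality and (\ref{eq:lines}). The cone of $N\to\iota^!\iota_*N$ is $N(D_i)[-1]$. So the cone of the unit is
$$M\otimes\pi_{i*}(\omega_{\pi_i})(2\kappa)[-1]=M\{-2\}.$$
The divisors $D_i$ and $D_{i\pm1}$ are transverse, and $\pi_i$ and $\pi_{i\pm1}$ restrict to the same isomorphism on their intersection. The line bundle $\cN_i\cN_{i\pm1+1}^{-1}$ is trivial there, so base change gives $F_{i\pm1}G_i\cong\mathrm{id}$. For $|i-j|>1$, both sides of each commutation relation are given by the correspondence $D_i\cap D_j$. The line bundles on it agree, by the formulas for $\pi_i^*\cN_j$.
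\end{proof}

The resolution of the diagonal of the $\mathbb P^1$-bundle $\pi_i$ gives, for $M$ on $D_i$, a triangle
\begin{equation}\label{eq:beil}
\pi_i^*\pi_{i*}M\longrightarrow M\longrightarrow \cN_i\otimes\pi_i^*\pi_{i*}(\cN_{i+1}^{-1}\otimes M)\{1\}.
\end{equation}
Since $\pi_{i*}\cN_i=0$, its second arrow is the unit of the adjunction for $\cN_i\otimes\pi_i^*$.

For $1\le i<2n$, let $Z_i$ be the scheme of pairs $(L,\tilde L)$ of points of $\cY_n$ with $L_j=\tilde L_j$ for $j\ne i$. Let $p_1,p_2$ be its projections, and put $T_i=p_{1*}p_2^*$. Put also $\cM_i=\cO(D_0+\dots+D_{i-1})=\cL_i((2i-2)\kappa)$. We denote tensoring with a line bundle by the line bundle itself.

\begin{prop}\label{prop:cross}
The functor $T_i$ is the fibre of the unit $\mathrm{id}\to G_iF_i\{1\}$. Its right adjoint is $\cM_i^{-1}T_i\cM_{i+1}$. On $\cD_n$ we have $\cM_1\cong\mathrm{id}$.
\end{prop}
\begin{proof}
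Consider the $\mathbb P^1$-bundle over $\cY_n$ of all $\tilde L_i$ between $L_{i+1}$ and $L_{i-1}$. In it, $Z_i$ is the divisor where the composite $\tilde\cL_{i+1}\to\cL_i\xrightarrow{z}\cL_{i+1}$ vanishes. It is the sum of the section $\Delta=\{\tilde L_i=L_i\}$ and the preimage $W$ of $D_i$.

Thus $\cO_{Z_i}$ is the fibre product of $\cO_\Delta$ and $\cO_W$ over $\cO_{\Delta\cap W}$. So $T_i$ is the fibre of the composite of $\mathrm{id}\to\iota_*\iota^*$ with the second arrow of (\ref{eq:beil}). This composite is the unit.

The adjunction formula gives
$$\omega_{p_1}=\tilde\cL_{i+1}\tilde\cL_i^{-1}\otimes\tilde\cL_{i+1}^{-1}\cL_{i+1}(2\kappa)=\cM_{i+1}\tilde\cM_i^{-1}.$$
The right adjoint of $T_i$ is $p_{2*}(\omega_{p_1}\otimes p_1^*-)$, and $Z_i$ is symmetric. This gives the second claim.

Finally, if $M$ is supported above $\cS_n$, the cone of $M\to M(D_0)$ is supported in the smooth locus, by Lemma \ref{lem:crit}. It is therefore perfect.
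\end{proof}

\subsection{Two Koszul resolutions}
Put $L'_i=z^{i-n}L_{2n-i}$. A point of $\cY_n$ is then a pair of chains
$$L_0\supset\dots\supset L_n=L'_n\subset\dots\subset L'_0$$
such that $L_0'$ is a complement of $L_-$. For $\delta\in\{0,1\}$, let $C_\delta\subset\cS_n$ be defined by $L_0'=L_0$ and $L_i\subset L'_{i-\delta}$ for $1\le i\le n$. Note that $C_0\cong Y_n$. If $\mu$ vanishes on a subscheme $C\subset\cY_n$, we write $\cO_C$ for the structure sheaf of $C\times\{\xi=0\}\subset\cX_n$.

\begin{lem}\label{lem:cox}
The scheme $C_1$ has codimension $n$ in $\cY_n$, and $T_1T_2\cdots T_{n-1}\cO_{C_0}\cong\cO_{C_1}$.
\end{lem}
\begin{proof}
Let $C^k$ be defined by $L_j=L'_j$ for $j<k$ and $L_j\subset L'_{j-1}$ for $j\ge k$. Then $C^n=C_0$ and $C^1=C_1$.

We claim that $p_1$ maps $p_2^{-1}(C^{k+1})\subset Z_k$ isomorphically onto $C^k$. The inverse is obtained by putting $\tilde L_k=L'_k$. This gives a chain: the scalar by which $z$ acts on $L'_k/L_{k+1}$ is the difference of its traces on $L_k'/L_n$ and $L_{k+1}/L_n$, which are zero.

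The projection $C^{k+1}\to Y_{k+1}$ is locally a product, as one sees by choosing a basis of $L_k$ adapted to $L_{k+1}$. So the equation of $D_k$ is not a zero divisor on $C^{k+1}$. Hence $p_2^{-1}(C^{k+1})$ is a Cartier divisor in a $\mathbb P^1$-bundle over $C^{k+1}$. It has the same dimension as $C^{k+1}$, and the derived pullback of $\cO_{C^{k+1}}$ is its structure sheaf. Thus $T_k\cO_{C^{k+1}}=\cO_{C^k}$.
\end{proof}

Let $V$ be the vector field on $Y_n$ induced by $\theta$. It is tangent to $D=D_1+\dots+D_{n-1}$. Contraction with $V$ defines a complex $K_\delta$ with terms
$$K_\delta^{-p}=\Omega^p_{Y_n/\Bbbk}(\log\delta D)(0,-2p).$$
For an equivariant complex $K$ on $Y_n$, put $\mathbb H^{i,j}(K)=\bigoplus_r\mathbb H^{i-r}(Y_n,K)_{(r,j)}$.

\begin{prop}\label{prop:koszul}
For any line bundle $\cM$ on $\cY_n$,
$$\Hom^{i,j}(\cO_{C_\delta},\cM\otimes\cO_{C_0})\cong\mathbb H^{i,j}(K_\delta\otimes\cM).$$
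This comes from a quasi-isomorphism of complexes of sheaves. For $\delta=0$ and $\cM=\cO$ it sends the identity to $1$.
\end{prop}
\begin{proof}
\emph{Equations for $C_\delta$.} The bundle $E=\mathbb K/(L_n+L_-)$ is identified with both $L_0/L_n$ and $L'_0/L_n$. So it carries two flags $E_i,E'_i$ and two nilpotent operators $\zeta,\zeta'$ induced by $z$. Let $v:\Bbbk^2\to E$ be the obvious map. Let $w:E=L_0'/L_n\to\Bbbk^2$ take the coefficient of $z^{-1}$. Then
$$\zeta'=\zeta+vw,\qquad A_1=wv,$$
and $w=0$ if and only if $L'_0=L_0$.

Put $\cH^r=\{f\in\End E: fE_i\subset E'_{i+r}\text{ for all }i\}$. The formula
$$\psi(f,\omega)=\big(\zeta'f-f\zeta-v\omega,\ \ \delta\tr(v\omega)\big)$$
defines a bundle map
$$\psi:\ \End E/\cH^{-\delta}\oplus\Hom(E,\Bbbk^2)(2\kappa)\longrightarrow\big(\End E/\cH^{1-\delta}\oplus\cO^{\oplus\delta}\big)(2\kappa).$$
The section $\chi=(1,w)$ lies in $\mathcal B=\ker\psi$, and its zero scheme is $C_\delta$. Moreover $\mu=\nu(\chi)$, where $\nu(f,\omega)=\tr(\theta\omega v)$.

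\emph{The bundle $\mathcal B$ on $C_0$.} The scheme $Y_n$ is the free quotient, by the stabilizer of a fixed flag, of the space of pairs $(\zeta,v)$ such that $\zeta\in\cH^1$ and the image of $v$ generates $E$ under $\zeta$. So its tangent bundle is the cokernel of the subbundle inclusion
$$\cH^0\to\cH^1(2\kappa)\oplus\Hom(\Bbbk^2,E),\qquad g\mapsto([g,\zeta],gv).$$
The $D_i$ are the zero loci of the $n-1$ entries of $\zeta$ in $\cH^1/\cH^2$. The diagonal torus modulo scalars rescales these entries independently. Hence the logarithmic tangent bundle is the cokernel of the same map from $\cH^1\oplus\cO\cdot1$ to $\cH^2(2\kappa)\oplus\Hom(\Bbbk^2,E)$.

On $C_0$, the orthogonal of $\cH^r$ for the trace form is $\cH^{1-r}$. So, up to signs and a twist, these two maps are the transposes of $\psi$ for $\delta=0$ and $\delta=1$. Thus $\psi$ is surjective near $C_0$, the bundle $\mathcal B$ has rank $n$ there, and
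$$\mathcal B|_{C_0}\cong\Omega^1(\log\delta D)(2\kappa).$$
Under this isomorphism $\nu$ is the tangent vector $(0,v\theta)$, that is, $\pm V$.

\emph{The resolution.} We may work near $C_0$. By Lemma \ref{lem:cox}, $(\chi,\xi)$ is a regular section of $\mathcal B\oplus\cO$. The equation of $\cX_n$ is its pairing with $(\nu,-\eta)$. The resolution of Shamash and Eisenbud \cite[\S7]{Ei} is built from these data. It shows that $R\mathcal{H}om_{\cX_n}(\cO_{C_\delta},\cM\otimes\cO_{C_0})$ is
$$\textstyle\bigwedge(\mathcal B\oplus\cO)\otimes\cM\otimes\cO_{Y_n}[\eta][u],$$
with $\bigwedge^p$ in degree $p$. The differential is $(\chi,\xi)\wedge-$ plus $u$ times contraction with $(\nu,-\eta)$, and the first term vanishes on $C_0\times\{\xi=0\}$. After inverting $u$, the Koszul factor of $\eta$ cancels. Finally $\Omega^p(2p\kappa)[-p]$ becomes $\Omega^p(0,-2p)[p]$, which gives $K_\delta$.
\end{proof}

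\section{Realization of the arc algebra}
\subsection{Morphisms between matchings}
On $\cX_0=\{\xi\eta=0\}$, put $P_\emptyset=\cO/\xi$. Its periodic free resolution gives $\Hom^\bullet(P_\emptyset,P_\emptyset)=\Bbbk$, concentrated in $i=0$.

For a matching $a$, let $P_a\in\cD_n$ be obtained from $P_\emptyset$ by applying the cups that build $a$. By Proposition \ref{prop:TL}, it does not depend on their order. It is a line bundle on $\Lambda_a\times\{\xi=0\}$, where $\Lambda_a\subset\cS_n$ is an iterated $\mathbb P^1$-bundle. For example, $P_o=\cN_1\cdots\cN_n\otimes\cO_{C_0}$.

\begin{lem}\label{lem:pure}
The module $\Hom^\bullet(P_a,P_b)$ is concentrated in $i=0$, and is free over $\Bbbk$ of graded rank $q^{n-|ab|}(1+q^2)^{|ab|}$. There is a linear form $\tr_a$ on $\Hom^\bullet(P_a,P_a)$ such that $\tr_a(gf)$ is a perfect pairing between $\Hom^\bullet(P_a,P_b)$ and $\Hom^\bullet(P_b,P_a)$.
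\end{lem}
\begin{proof}
Let $F$ be the composite of the caps corresponding to $a$. By adjunction,
\begin{align*}
\Hom^\bullet(P_a,M)&=\Hom^\bullet(P_\emptyset,FM\{-n\}),\\
\Hom^\bullet(M,P_a)&=\Hom^\bullet(FM\{n\},P_\emptyset).
\end{align*}
By Proposition \ref{prop:TL}, $FP_b$ is an iterated extension of objects $P_\emptyset\{j\}$, with multiplicities given by $(q+q^{-1})^{|ab|}$. These extensions split, which gives the rank. For $M=P_b$ the two modules above are then dual to each other, naturally in $M$. By naturality the duality has the form $\tr_a(gf)$.
\end{proof}

\begin{prop}\label{prop:arc}
The graded category with objects $P_a$ is isomorphic to $H_n$, compatibly with the cup functors.
\end{prop}
\begin{proof}
We first take $\Bbbk=\Z[h]$ and verify the hypotheses of Proposition \ref{prop:recog}. By Lemma \ref{lem:pure}, the morphism spaces embed in their localizations at $h$.

\emph{Idempotents.} After inverting $h$, the matrix $\theta$ is diagonalizable. By Lemma \ref{lem:crit}, the non-smooth locus of $\cX_n$ above $\cS_n$ is then a disjoint union of sections $p_\lambda$, indexed by the weights. At $p_\lambda$, the matrix $\theta$ acts on $\cL_i$ by $h\lambda_i$. Decomposition according to supports gives central orthogonal idempotents $\epsilon_\lambda$ on the localized morphism spaces.

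We have $p_\lambda\in D_i$ if and only if $\lambda_i\ne\lambda_{i+1}$, and then $\pi_i$ deletes these two entries. Therefore
\begin{equation}\label{eq:idem}
G_i(\epsilon_{\lambda'})=\epsilon_{\lambda^-}+\epsilon_{\lambda^+},
\end{equation}
where $\lambda^-$ and $\lambda^+$ are obtained from $\lambda'$ by inserting $01$ and $10$. Also $p_\lambda\in\Lambda_a$ if and only if $\lambda$ is compatible with $a$. In that case $\epsilon_\lambda P_a\ne0$. Indeed, if the structure sheaf of a smooth subvariety is perfect at a point, so is the residue field, and the point is regular. There are $2^n$ compatible weights and $\Hom^\bullet(P_a,P_a)$ has rank $2^n$. Hence
\begin{equation}\label{eq:rk1}
\epsilon_\lambda\Hom^\bullet(P_a,P_a)[h^{-1}]=\Z[h^{\pm1}]\epsilon_\lambda.
\end{equation}

\emph{The operators $x_i$.} We claim that $x_i=\sum_\lambda h\lambda_i\epsilon_\lambda$ is an endomorphism of $P_a$ before inverting $h$.

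Suppose first that $a=o$ and $i\le n$. We use the Chern classes of Carrell and Lieberman \cite{CL}. Choose homogeneous local generators $s_\alpha$ of $\cL_i$ on $Y_n$. The functions $\theta(s_\alpha)/s_\alpha$ and the forms $\pm d\log(s_\alpha/s_\beta)$ define a \v Cech cocycle of $K_0$. Its value at $p_\lambda$ is, up to a global sign, $h\lambda_i$. By Proposition \ref{prop:koszul} it gives $x_i$.

In general, let $(i,j)$ be an arc of $a$ with $i<j$. This arc and those enclosing it form a nested matching, from which $a$ is obtained by cups. So (\ref{eq:idem}) gives the claim for $x_i$, and $x_j=h-x_i$. Thus $\Hom^\bullet(P_a,P_b)$ is an $R_{ab}$-module.

\emph{Condition 2.} Let $1_{ab}$ generate the lowest degree part of $\Hom^\bullet(P_a,P_b)$, which is a copy of $\Z$. We show by induction on $n$ that $\epsilon_\lambda1_{ab}$ is an isomorphism for $\lambda$ compatible with $a$ and $b$. Write $P_a=G_iP_{a'}$.

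Suppose that $b$ contains the arc $(i,i+1)$, so that $P_b=G_iP_{b'}$. The cone of the unit is $P_{b'}\{-2\}$, so $G_i$ is bijective on morphisms of lowest degree. Hence $1_{ab}=\pm G_i(1_{a'b'})$, and we conclude by (\ref{eq:idem}).

Otherwise $F_iP_b\cong P_{b'}$ for a matching $b'$, and adjunction identifies $\Hom^\bullet(P_a,P_b)$ with $\Hom^\bullet(P_{a'},P_{b'})$, up to a shift. For $\lambda'$ compatible with $a'$ and $b'$, exactly one weight $\lambda\in\{\lambda^-,\lambda^+\}$ is compatible with $b$. All weights compatible with $a$ and $b$ arise in this way. By (\ref{eq:idem}) and induction, $f=\epsilon_\lambda1_{ab}$ is a basis of $\epsilon_\lambda\Hom^\bullet(P_a,P_b)[h^{-1}]$. By Lemma \ref{lem:pure} there is $g$ with $\tr_a(gf)=1$. By (\ref{eq:rk1}), $gf$ is a unit multiple of $\epsilon_\lambda$. So $f$ is split injective, and (\ref{eq:rk1}) for $P_b$ shows that it is an isomorphism.

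\emph{Condition 1.} Consider the map $R_{ab}\to\Hom^\bullet(P_a,P_b)$, $r\mapsto r1_{ab}$. It goes between free modules of the same graded rank, up to the shift by $n-|ab|$, so its determinant is an integer. It is an isomorphism after inverting $h$, so this integer is $\pm1$.

We have also seen that $G_i$ preserves the $x_j$ and the generators. So Proposition \ref{prop:recog} applies. The other ground rings follow by base change, since $\cX_n$, the $P_a$ and the modules $\Hom^\bullet(P_a,P_b)$ are flat over $\Z[h]$.
\end{proof}

\subsection{Generation}
\begin{prop}\label{prop:gen}
The objects $P_a\{j\}$ generate $\cD_n$ as a thick subcategory.
\end{prop}
\begin{proof}
Let $\mathcal T_n$ be the thick subcategory they generate. For $n=0$, both components of $\cX_0$ are affine spaces, so the twists of $\cO/\xi$ and $\cO/\eta$ generate. In $\cD_0$ these two sheaves agree up to shift and twist.

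Let $n>0$. By induction, $G_i\cD_{n-1}\subset\mathcal T_n$. Call $i$ \emph{good} if $\mathcal T_n$ is stable under $\cN_i^{\pm1}$. If $i<2n$ is good, then (\ref{eq:beil}) shows that $\mathcal T_n$ contains $\iota_*M$ for every complex $M$ on $D_i$ supported above $\cS_n$. Now the cone of $N\to N(D_i)$ has this form. So $\mathcal T_n$ is stable under $\cO(\pm D_i)$, and $i+1$ is good by (\ref{eq:lines}). The index $1$ is good by Proposition \ref{prop:cross}. Hence all indices are good.

A point of $\cS_n$ is a closed walk in the tree of homothety classes of lattices, so it backtracks. This means that $\cS_n\subset D_1\cup\dots\cup D_{2n-1}$ as sets. Every sheaf supported above $\cS_n$ is therefore a finite extension of sheaves $\iota_*M$ as above.
\end{proof}

\subsection{The equivalence}
By Lemma \ref{lem:pure} and Proposition \ref{prop:arc}, the dg category with objects $P_a\{j\}$ has cohomology only in degree $0$, where it is $H_n$. So restricting $R\Hom(-,M)$ to it defines an exact functor $\Phi$ from $\hD_n$ to the derived category of graded $H_n$-modules. The Jucys-Murphy braids are $J_1=1$ and $J_{i+1}=\sigma_iJ_i\sigma_i$.

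\begin{thm}[\textbf{Realization of the arc algebra}]\label{thm:main}
\leavevmode
\begin{enumerate}
\item The functor $\Phi$ restricts to an equivalence $\cD_n\simeq K^b(H_n\text{-}\mathrm{proj})$, sending $P_a$ to the projective module of $a$.
\item It intertwines $G_i$, $F_i$ and $T_i$ with the cup, the cap and the crossing $\sigma_i$. It intertwines tensoring by $\cM_i$ with the action of $J_i^{-1}$.
\item If $\Bbbk$ is $\Z$ or a field, then $\Phi$ induces an equivalence from the idempotent completion of $\hD_n$ onto $D^b(H_n\text{-}\mathrm{mod})$.
\end{enumerate}
\end{thm}
\begin{proof}
The map $\Hom(M,N)\to\Hom(\Phi M,\Phi N)$ is bijective for $M=P_a[i]\{j\}$ and any $N$. By Proposition \ref{prop:gen} it is bijective for all $M\in\cD_n$. This gives 1.

An exact dg functor on $K^b(H_n\text{-proj})$ which preserves projective modules is determined by its restriction to them. So $G_i$ corresponds to the cup, by Proposition \ref{prop:arc}, and its adjoint $F_i$ corresponds to the cap. By Proposition \ref{prop:cross}, $T_i$ corresponds to $\sigma_i$. In particular $T_i$ is an equivalence of $\cD_n$, whose inverse is its right adjoint. Hence
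$$\cM_1\cong\mathrm{id},\qquad\cM_{i+1}\cong T_i^{-1}\cM_iT_i^{-1}.$$
This gives 2 on $\cD_n$. Each of these functors has a left adjoint preserving the subcategories $\cD$, so 2 extends to $\hD_n$ by the definition of $\Phi$.

\emph{Full faithfulness.} Let $h=0$. The complex $\Phi M$ has bounded, finitely generated cohomology, because applying $n$ caps to $M$ gives an object of $\hD_0=\cD_0$.

Let $f_1,\dots,f_s$ be the entries of $A$. Let $B_r$ be the Koszul complex of $f_1^r,\dots,f_s^r$, placed in degrees $0,\dots,s$. Then $B_r\otimes M$ lies in $\cD_n$. The fibre of $B_r\otimes M\to M$ is an iterated extension of objects $M[m]\{j\}$ with $m\ge2r-s$, because each $f_l$ has first degree at least $2$. By Lemma \ref{lem:fg}(3), for $r\gg0$,
$$\Hom(M,N)\cong\Hom(B_r\otimes M,N).$$
The same holds after applying $\Phi$, since $\Phi M$ and $\Phi N$ are bounded. So $\Phi$ is fully faithful.

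\emph{Density.} The algebra $H_n$ is nonnegatively graded and finite over $\Bbbk$, and its degree zero part is $\prod_a\Bbbk$. So $D^b(H_n\text{-mod})$ is generated by the shifts of the modules $S_a$ equal to $\Bbbk$ at $a$ and to $0$ elsewhere. Let $\mathcal I$ be the thick subcategory generated by the image of $\Phi$.

Let $Q\cong\mathbb A^n$ be the closed subscheme of $\cY_n$ where $L_i$ is generated by $z^ie_1$ and $e_2$ for $i\le n$, and
$$L_i'=\big(1+(g_1z^{-1}+\dots+g_nz^{-n})\theta\big)L_i.$$
On $Q$ we have $A_k=g_k\theta$, so $\mu=0$. The scheme $Q$ meets $\cS_n$ only in the reduced point $g=0$. This point lies on $D_i$, for $i\geq1$, only when $i=n$, so $Q$ meets $\Lambda_a$ only when $a=o$.

Let $M$ be the structure sheaf of $Q\times\{\eta=0\}$. Its support is transverse to that of $P_o$ in $\cY_n\times\mathbb A^2$. So the Ext groups from $P_o$ to $M$ on this ambient scheme amount to a single copy of $\Bbbk$. By (\ref{eq:u}), $\Ext^*_{\cX_n}(P_o,M)$ is free of rank one over $\Bbbk[u]$. Hence $\Phi M$ is a shift of $S_o$, and $S_o\in\mathcal I$.

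The category $\mathcal I$ is stable under the self-adjoint functors $U_i=G_iF_i$. Write $u_ib$ for the matching obtained by applying the $i$-th Temperley-Lieb generator to $b$. Suppose that $a$ contains the arc $(i,i+1)$. By adjunction, $U_iS_a$ has one copy of $S_a$ in each of the degrees $\pm1$. In degree $0$ it has the sum of the $S_b$ with $b\ne a$ and $u_ib=a$, and it vanishes in other degrees. Filtering by degree, we see that $S_{u_ib}\in\mathcal I$ implies $S_b\in\mathcal I$.

The diagram made of nested cups and nested caps is a product of Temperley-Lieb generators, and it sends every matching to $o$. So all the $S_b$ lie in $\mathcal I$.
\end{proof}

\begin{rmq}
Bending identifies matchings with the Temperley-Lieb diagrams on $n$ strands. So the Grothendieck group of $\cD_n$, with the operators $U_1,\dots,U_{n-1}$, is the regular representation of the Temperley-Lieb algebra. The classes of the $P_a$ form its Kazhdan-Lusztig basis.
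\end{rmq}

\section{Applications to Khovanov homology}
\subsection{Coxeter knots}
\begin{thm}\label{thm:cox}
Let $k_1,\dots,k_n\in\Z$ and $\delta\in\{0,1\}$. Put
$$\beta=J_1^{k_1}\cdots J_n^{k_n}(\sigma_1\cdots\sigma_{n-1})^\delta,\qquad \cM=\cO\Big(\sum_{l=1}^{n-1}(k_{l+1}+\dots+k_n)D_l\Big).$$
Let $\mathsf L$ be the mirror image of the closure of $\beta$. Over $\Z[h]$, $\Z$ or any field,
$$\Kh^{i,\,n-\mathrm{wr}(\beta)-j}(\mathsf L)\cong\mathbb H^{i,j}(K_\delta\otimes\cM).$$
\end{thm}
\begin{proof}
Since $J_1=1$, we may assume that $\sum k_l=0$. Then $\cM=\prod\cM_l^{k_l}$. By (\ref{eq:closure}) for $\beta^{-1}$ and Theorem \ref{thm:main}, the left-hand side is
$$\Hom^{i,j}\big((T_1\cdots T_{n-1})^\delta P_o,\ \cM\otimes P_o\big).$$
The line bundle $\cN_1\cdots\cN_n$ depends only on $L_n$, so it commutes with $T_1,\dots,T_{n-1}$. We may therefore replace $P_o$ by $\cO_{C_0}$. Now apply Lemma \ref{lem:cox} and Proposition \ref{prop:koszul}.
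\end{proof}
For $\delta=1$, the closures of the braids $\beta$ are the \textbf{Coxeter knots}.

\begin{cor}
For coprime $m,n>0$, the integral Khovanov homology of the negative torus knot $T(-m,n)$ is
$$\Kh^{i,\,n-m(n-1)-j}\cong\mathbb H^{i,j}\Big(K_1\otimes\cO\Big(\sum_{l=1}^{n-1}\Big\lfloor\frac{m(n-l)}{n}\Big\rfloor D_l\Big)\Big).$$
The same formula holds with $K_0$ in place of $K_1$ when $n$ divides $m$.
\end{cor}
\begin{proof}
Define the $k_l$ by $k_1+\dots+k_l=\lceil lm/n\rceil$. If $n$ divides $m$ and $\delta=0$, then $\beta$ is a power of the full twist. In the coprime case, with $\delta=1$, the closure of $\beta$ is $T(m,n)$. This is a case of \cite[Proposition 7.5]{GL}, and we recall the argument to fix conventions.

Place the strands at increasing distances from the core of the solid torus, so that $J_l$ turns the $l$-th strand once around the core. The closure consists of an arc along which this distance is monotone, and of a radial segment. It depends only on the homotopy class of the arc in the torus punctured at the segment. In the plane covering this torus, the arc goes from $(0,0)$ to $(n,m)$ and crosses the $l$-th vertical line just below height $k_1+\dots+k_l$. So it is homotopic to the straight segment.
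\end{proof}

\begin{exple}
Let $\Bbbk=\Z$. Away from $D_0\cup D$, the lattice $L_n$ is generated by $z^ne_1$ and $e_2-y(z)e_1$, where $y(z)=y_0+\dots+y_{n-1}z^{n-1}$. There the differential sends $dy(z)$ to $y(z)^2 \bmod z^n$, which is the complex of \cite{GOR}.

For $(m,n)=(3,2)$, we may remove $D_0$, where $V$ does not vanish. We obtain the subcomplex spanned over $\Z[y_0]\otimes\bigwedge[dy_0]$ by $1$, $y_1$ and $dy_1$. Its homology is free on four classes, together with a copy of $\Z/2$ generated by $y_0y_1$. The free generators have Khovanov bidegrees $(0,-1)$, $(0,-3)$, $(-2,-5)$, $(-3,-9)$, and the torsion lies in $(-2,-7)$. This is the homology of the left-handed trefoil.
\end{exple}

\subsection{Torsion in twist families}
\begin{thm}\label{thm:tors}
Let $\mathsf L_k$, for $k\in\Z$, be obtained from a fixed link diagram by inserting $k$ full twists on $r$ given parallel strands. Then one positive integer annihilates the torsion of $\Kh(\mathsf L_k;\Z)$ for all $k$.
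\end{thm}
\begin{proof}
A link and its mirror image have isomorphic torsion, so it suffices to treat negative twists. After an isotopy, the diagram consists of two fixed tangles with $2n$ ends, separated by the twists on the first $r$ strands. The full twist on these strands is $J_1\cdots J_r$. By Theorem \ref{thm:main} and adjunction, there are $M,N\in\cD_n$ such that, up to grading shifts,
$$\Kh(\mathsf L_{-k};\Z)\cong\Hom^\bullet(M,\cM^k\otimes N),\qquad\cM=\det(L_0/L_r).$$
The line bundle $\cM$ is generated by its Pl\"ucker sections. By Lemma \ref{lem:fg}(2), the direct sum of these groups over $k\ge0$ is a Noetherian module. Its $\Z$-torsion is a submodule, hence is finitely generated, hence is annihilated by a single positive integer.
\end{proof}

\end{document}
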